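\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{indentfirst}
\usepackage{enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{colorlinks, linkcolor={red}, citecolor={blue}, urlcolor={black}}

\allowdisplaybreaks

\newcommand\ceil[1]{\left\lceil#1\right\rceil}
\newcommand\floor[1]{\left\lfloor#1\right\rfloor}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\ex}{ex}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{F\"uredi's conjecture on generalised 4-cycles in triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

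\maketitle

\begin{abstract}
In 1977, Erd\H{o}s asked how many edges an $r$-uniform hypergraph on $n$ vertices can have if all of its pairs of disjoint edges have distinct unions. F\"uredi conjectured an answer in 1984. Recently, Huang, Ma and Yang settled the case $r\geq4$ and left open the case $r=3$, where the conjectured upper bound is $\binom n2$ and Pikhurko and Verstra\"ete had proved $\frac{13}9\binom n2$. In this paper, we prove the bound $\binom n2$ for every $n$. We also show that it is attained only by the hypergraphs obtained from Steiner systems $S(2,5,n)$ by taking all triples inside each block.
\end{abstract}

\section{Introduction}

The \textit{Tur\'an number} $\ex(n,\mathcal F)$ of a family $\mathcal F$ of $r$-uniform hypergraphs is the largest size of an $n$-vertex $r$-uniform hypergraph that is \textit{$\mathcal F$-free}, meaning that it has no subgraph in $\mathcal F$. We identify a hypergraph $H$ with its edge set, so its size is $|H|$. Background on hypergraph Tur\'an problems can be found in \cite{Kee11}.

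A \textit{generalised 4-cycle} consists of four distinct edges $A,B,C,D$ with
\[A\cup B=C\cup D\quad\text{and}\quad A\cap B=C\cap D=\emptyset.\]
Let $\cC_4^r$ be the family of all $r$-uniform generalised 4-cycles. For $r=2$, its only member is the usual 4-cycle, whose Tur\'an number is well known to be $(1/2+o(1))n^{3/2}$. In 1977, Erd\H{o}s \cite{Erd77} asked for the value of $\ex(n,\cC_4^r)$ when $r\geq3$. Its order of magnitude was found by F\"uredi.

\begin{theorem}[\cite{Fur84}]\label{thm:furedi}
For all $n\geq r\geq3$,
\[\binom{n-1}{r-1}+\floor{\frac{n-1}r}\leq\ex(n,\cC_4^r)<\frac72\binom n{r-1}.\]
\end{theorem}

The lower bound comes from taking all edges through one vertex, together with a maximum matching on the other vertices. F\"uredi observed that one can sometimes do better when $r=3$. A \textit{Steiner system} $S(2,5,n)$ is a family of 5-element subsets of an $n$-element set, called \textit{blocks}, such that every pair lies in exactly one block. Taking all triples inside each block gives a $\cC_4^3$-free hypergraph with exactly $\binom n2$ edges. He conjectured that these constructions are best possible, in the following sense.

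\begin{conjecture}[\cite{Fur84}]\label{conj}
For every $r\geq4$ and every sufficiently large $n$, the lower bound in Theorem~\ref{thm:furedi} is exact. For $r=3$ and every sufficiently large $n$, $\ex(n,\cC_4^3)\leq\binom n2$.
\end{conjecture}

Mubayi and Verstra\"ete \cite{MV04} reduced the constant $7/2$ in Theorem~\ref{thm:furedi} to $3+o(1)$. Pikhurko and Verstra\"ete \cite{PV09} reduced it further to $\min\{7/4,1+2/\sqrt r\}+o(1)$, and obtained a stronger bound for triple systems.

\begin{theorem}[\cite{PV09}]\label{thm:PV}
For every $n$, $\ex(n,\cC_4^3)\leq\frac{13}9\binom n2$.
\end{theorem}

Very recently, Huang, Ma and Yang \cite{HMY} settled the problem for $r\geq4$. Several steps of their argument need $r\geq4$, and they single out $r=3$ as the remaining case. To our knowledge, Theorem~\ref{thm:PV} was the best upper bound in this case, so even the asymptotic value of $\ex(n,\cC_4^3)$ was unknown.

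In this paper, we prove Conjecture~\ref{conj} for $r=3$, with no assumption on $n$. It follows from an inequality between three parameters of a 3-uniform hypergraph $H$. The \textit{shadow} $\partial H$ is the set of pairs that lie in an edge. A pair $\{x,y\}$ is a \textit{diagonal} if there is a pair $P$ such that $P\cup\{x\}$ and $P\cup\{y\}$ are both edges. We denote the set of diagonals by $D(H)$.

\begin{theorem}\label{thm:mainbound}
Every $\cC_4^3$-free 3-uniform hypergraph $H$ satisfies
\[2|H|\leq|\partial H|+|D(H)|.\]
In particular, $\ex(n,\cC_4^3)\leq\binom n2$ for every $n$.
\end{theorem}

Together with Theorem~\ref{thm:furedi}, this gives $\ex(n,\cC_4^3)=\binom n2-O(n)$. We then determine when the upper bound is attained.

\begin{theorem}\label{thm:mainextremal}
Let $n\geq3$. A $\cC_4^3$-free 3-uniform hypergraph on $n$ vertices has $\binom n2$ edges if and only if it consists of all triples inside the blocks of a Steiner system $S(2,5,n)$. Consequently, $\ex(n,\cC_4^3)=\binom n2$ if and only if $n\equiv1,5\pmod{20}$.
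\end{theorem}

Counting pairs that have a common neighbour in the link of a vertex is also the starting point of the earlier bounds in \cite{Fur84,MV04,PV09}. Our proof shares out both the shadow and the diagonals among the edges. The share of an edge turns out to depend only on an auxiliary tripartite graph, through its part sizes and the sum $\sum_v1/(\deg(v)+1)$ familiar from the Caro--Wei bound \cite{Car79,Wei81}. We show that every edge gets a large enough share, apart from edges of one special type, whose deficit is covered by neighbouring edges.

Section~\ref{sec:method} sets up the weighting and reduces Theorem~\ref{thm:mainbound} to a problem about tripartite graphs. We solve this problem and prove Theorem~\ref{thm:mainbound} in Section~\ref{sec:bound}, and deduce Theorem~\ref{thm:mainextremal} in Section~\ref{sec:extremal}. Section~\ref{sec:conclusion} contains some open questions.

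\section{The weighting method}\label{sec:method}

From now on, $H$ is a $\cC_4^3$-free 3-uniform hypergraph. We write $xy$ and $xyz$ for the sets $\{x,y\}$ and $\{x,y,z\}$.

\subsection{Common links}

\begin{definition}[Neighbourhood, common link]
Let $x,y$ be distinct vertices of $H$.
\begin{itemize}
\item The \textit{neighbourhood} of $xy$ is $N(xy)=\{z\mid xyz\in H\}$.
\item The \textit{common link} $K(xy)$ is the set of pairs $P$ such that $P\cup\{x\}\in H$ and $P\cup\{y\}\in H$.
\end{itemize}
\end{definition}

Thus $xy\in\partial H$ if and only if $N(xy)\neq\emptyset$, and $xy\in D(H)$ if and only if $K(xy)\neq\emptyset$. We use the assumption on $H$ only through the following standard observation.

\begin{lemma}\label{lemma:intersecting}
A 3-uniform hypergraph is $\cC_4^3$-free if and only if no common link contains two disjoint pairs.
\end{lemma}
\begin{proof}
If $P,Q\in K(xy)$ are disjoint, then $P\cup\{x\}$, $Q\cup\{y\}$, $P\cup\{y\}$ and $Q\cup\{x\}$ form a generalised 4-cycle. Conversely, two different partitions of a 6-element set into two triples differ by exchanging two elements, so every member of $\cC_4^3$ has this form.
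\end{proof}

\subsection{Local graphs}

We now attach a graph to every edge of $H$.

\begin{definition}[Local graph]
Let $e=abc$ be an edge of $H$.
\begin{itemize}
\item The graph $T_e$ has three disjoint parts $V_a,V_b,V_c$. For $i\in e$, the part $V_i$ contains one vertex $x_i$ for each $x\in N(e\setminus\{i\})\setminus\{i\}$. We call $x_i$ a \textit{copy} of $x$.
\item If $\{i,j,l\}=\{a,b,c\}$, then $x_i\in V_i$ and $y_j\in V_j$ are adjacent if and only if $x\neq y$ and $xyl\in H$. There are no edges inside the parts.
\item A \textit{local graph} is an induced subgraph of some $T_e$. Its parts are again denoted by $V_a,V_b,V_c$, and may be empty.
\item A vertex of a local graph is \textit{mixed} if it has neighbours in both of the other parts, and is \textit{pure} otherwise.
\end{itemize}
\end{definition}

\begin{lemma}\label{lemma:local}
Let $e=abc\in H$.
\begin{enumerate}[label=(\roman*)]
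\item In $T_e$, we have $|V_a|+1=|N(bc)|$, and $\deg(x_a)+1=|K(ax)|$ for every $x_a\in V_a$.
\item In any local graph, a mixed vertex has exactly two neighbours, and they are copies of the same vertex of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first equality in (i) is immediate. For the second, note that $bc\in K(ax)$. By Lemma~\ref{lemma:intersecting}, every other member of $K(ax)$ has the form $by$ or $cy$ with $y\notin\{a,b,c,x\}$. We have $by\in K(ax)$ if and only if $aby,xby\in H$, that is, if and only if $y_c$ is a neighbour of $x_a$. Similarly, $cy\in K(ax)$ if and only if $y_b$ is a neighbour of $x_a$. This proves (i).

If $x_a$ is adjacent to $y_c$ and $z_b$, then $by,cz\in K(ax)$. These pairs intersect, so $y=z$. As this holds for every such choice of $y_c$ and $z_b$, (ii) follows.
\end{proof}

\subsection{Reduction to a local problem}

\begin{definition}[Weight]
Let $T$ be a local graph.
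\begin{itemize}
\item The \textit{weight} of a vertex $v$ is $w(v)=1/(\deg(v)+1)$. For a set $S$ of vertices, let $w(S)=\sum_{v\in S}w(v)$.
\item The \textit{weight} of $T$ is $W(T)=R(T)+w(V(T))$, where
\[R(T)=\frac2{|V_a|+1}+\frac2{|V_b|+1}+\frac2{|V_c|+1}.\]
\end{itemize}
\end{definition}

Note that every mixed vertex has weight $1/3$.

\begin{proposition}\label{prop:count}
We have $\sum_{e\in H}R(T_e)=2|\partial H|$ and $\sum_{e\in H}W(T_e)=2|\partial H|+2|D(H)|$.
\end{proposition}
\begin{proof}
A pair $P\in\partial H$ lies in $|N(P)|$ edges $e$. By Lemma~\ref{lemma:local}(i), it contributes $2/|N(P)|$ to $R(T_e)$ for each of them. This gives the first identity.

Each vertex $x_a$ of a graph $T_e$ corresponds to the diagonal $ax$, and has weight $1/|K(ax)|$. A diagonal $xy$ arises in this way exactly $2|K(xy)|$ times, namely once from $P\cup\{x\}$ and once from $P\cup\{y\}$ for each $P\in K(xy)$. Hence $\sum_{e\in H}w(V(T_e))=2|D(H)|$, which gives the second identity.
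\end{proof}

Therefore, Theorem~\ref{thm:mainbound} is equivalent to the statement that $W(T_e)$ is at least 4 on average.

\section{Proof of Theorem~\ref{thm:mainbound}}\label{sec:bound}

In this section, we bound the weight of a local graph from below. Two types of local graph play a special role.

\begin{definition}
Let $T$ be a local graph.
\begin{itemize}
\item $T$ is \textit{exceptional at $i$} if $V_i$ consists of a single vertex, this vertex has degree 1, and its neighbour is mixed. If $u$ is the other neighbour of this mixed vertex, then $\deg(u)+1$ is the \textit{index} of $T$ at $i$. We say that $T$ is \textit{exceptional} if it is exceptional at some $i$.
\item $T$ is a \textit{hexagon} if it is a 6-cycle formed by three copies of each of two vertices of $H$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:local}
Let $T$ be a local graph.
\begin{enumerate}[label=(\roman*)]
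\item If $T$ is exceptional at $i$ with index $k$, then $W(T)\geq\frac{23}6+\frac1k$.
\item If $T$ is not exceptional, then $W(T)\geq4$. Moreover, if $W(T)=4$, then $R(T)>2$ or $T$ is a hexagon.
\end{enumerate}
\end{theorem}

Exceptional graphs can indeed have weight below 4. For example, let $X,Y$ be disjoint sets of size $m$, let $a\in X$ and $c,z\in Y$, and let $b,a'$ be two further vertices. Take all triples $bxy$ with $x\in X$ and $y\in Y$, together with $a'bc$, $a'bz$, $acz$ and $a'cz$. This hypergraph is $\cC_4^3$-free, and $W(T_{abc})=\frac{23}6+\frac3{m+1}-\frac1m$, which is less than 4 for $m\geq11$.

We first use Theorem~\ref{thm:local} to show that such deficits are always covered by nearby edges.

\begin{proposition}\label{prop:average}
We have $\sum_{e\in H}W(T_e)\geq4|H|$. If equality holds, then for every $e\in H$, the graph $T_e$ is not exceptional and $W(T_e)=4$.
\end{proposition}
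\begin{proof}
Call a pair \textit{thin} if it can be written as $ac$ so that, for some vertices $b,z,a'$ with $a,c,b,z,a'$ all distinct,
\[N(ac)=\{b,z\},\qquad K(bz)=\{ac,a'c\}\qquad\text{and}\qquad abz,\,a'bz\in H.\]
This labelling is unique up to exchanging $b$ and $z$. Let $k_1=|K(cz)|$ and $k_2=|K(bc)|$, and call the thin pair \textit{heavy} if $k_1,k_2\geq4$.

The three conditions say exactly that in $T_{abc}$ we have $V_b=\{z_b\}$, the only neighbour of $z_b$ is $a'_a$, and $a'_a$ is also adjacent to $z_c$. Hence, for an edge $e$ and $i\in e$, the graph $T_e$ is exceptional at $i$ if and only if $e\setminus\{i\}$ is thin. By Lemma~\ref{lemma:local}(i), the index of $T_{abc}$ at $b$ is $k_1$, and the index of $T_{acz}$ at $z$ is $k_2$.

Let $\beta(k)=\min\{\frac1k-\frac16,\frac16\}$. Each thin pair $ac$ assigns the following charges.
\begin{itemize}
\item It assigns $\beta(k_1)$ to $abc$ and $\beta(k_2)$ to $acz$.
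\item If it is heavy, it also assigns $\frac13-\frac1{k_1}-\frac1{k_2}$ to $abz$, which we call its \textit{donor}.
\end{itemize}
The charges assigned by a heavy pair sum to 0. Those assigned by any other thin pair have a positive sum, since one of them is $1/6$ and the other is greater than $-1/6$. Let $\gamma(e)$ be the total charge assigned to $e$. We claim that
\begin{equation}\label{eq:charge}
W(T_e)-4\geq\gamma(e)\quad\text{for every }e\in H,
\end{equation}
with strict inequality if $e$ is a donor. The proposition follows by summing over $e$, as equality in the sum forces there to be no thin pairs at all.

\textbf{Case 1.} $e$ is a donor.

Let $ac$ be a heavy pair with donor $e=abz$. In $T_e$, the vertex $a'_a$ is mixed, and we call it \textit{marked}. Its neighbours $c_z$ and $c_b$ have degrees $k_1-1\geq3$ and $k_2-1\geq3$, so they are pure and all their neighbours lie in $V_a$. If $x_a$ is a mixed neighbour of either of them, then it is adjacent to both by Lemma~\ref{lemma:local}(ii). Then $xbc,xcz\in H$, so $xc\in K(bz)$ and $x=a'$. Thus $a'_a$ is the only mixed neighbour of $c_z$ and of $c_b$. Also, a marked vertex and its neighbours determine $a$ and $c$, so different heavy pairs with donor $e$ mark different vertices.

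Delete the marked vertices one at a time, and let $T^*$ be the resulting local graph. Just before $a'_a$ is deleted, $c_z$ and $c_b$ still have all their neighbours, so the current size $s$ of $V_a$ is at least $k_1-1$. Therefore, this deletion decreases the weight of the graph by
\begin{align*}
\frac13-\frac1{k_1(k_1-1)}-\frac1{k_2(k_2-1)}-\frac2{s(s+1)}
&\geq\frac13-\frac3{k_1(k_1-1)}-\frac1{k_2(k_2-1)}\\
&>\frac13-\frac1{k_1}-\frac1{k_2}.
\end{align*}
In both $T_e$ and $T^*$, the vertices $c_z\in V_z$ and $c_b\in V_b$ have degree at least 2, and $|V_a|\geq2$. So neither graph is exceptional. In particular, $e$ contains no thin pair, and all of its charge is received as a donor. Hence $W(T_e)>W(T^*)+\gamma(e)\geq4+\gamma(e)$ by Theorem~\ref{thm:local}(ii).

\textbf{Case 2.} $T_e$ is exceptional.

By Case 1, $e$ is not a donor. If $e$ contains exactly one thin pair, and $k$ is the corresponding index, then $W(T_e)-4\geq\frac1k-\frac16\geq\gamma(e)$ by Theorem~\ref{thm:local}(i). Now suppose $e=abc$ contains more than one thin pair, and that $T_e$ is exceptional at $b$ with $V_b=\{z_b\}$ and mixed vertex $a'_a$. Every mixed vertex outside $V_b$ is adjacent to $z_b$, so $a'_a$ is the only mixed vertex. It follows that $T_e$ is exceptional at exactly $b$ and $c$, that $V_c=\{z_c\}$, and that both indices are 2. Hence $W(T_e)-4\geq\frac13=\gamma(e)$.

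If neither case applies, then $\gamma(e)=0$, and \eqref{eq:charge} follows from Theorem~\ref{thm:local}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainbound}]
By Propositions~\ref{prop:count} and~\ref{prop:average}, $4|H|\leq2|\partial H|+2|D(H)|$. If $H$ has $n$ vertices, then $|\partial H|$ and $|D(H)|$ are both at most $\binom n2$, so $|H|\leq\binom n2$.
\end{proof}

It remains to prove Theorem~\ref{thm:local}. We will need some elementary inequalities.

\begin{lemma}\label{lemma:ineq}
Let $p,q,s,m$ be non-negative integers.
\begin{enumerate}[label=(\alph*)]
\item $\frac{p+2}{q+1}+\frac q{p+1}\geq2$, with equality if and only if $q\in\{p,p+1\}$.
\item $\frac2{p+1}\geq1-\frac p6$.
\item $\frac1{s+m+1}+\frac m6$ is at least $\frac1{s+1}$ if $s\geq1$, and at least $\frac23$ if $s=0$.
\item $\frac1{s+m+1}+\frac m{12}$ is at least $\frac12-\frac s{12}$, and is also at least $\frac1{s+1}$ if $s\geq2$.
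\end{enumerate}
\end{lemma}
\begin{proof}
After clearing denominators, (a) becomes $(p-q)(p-q+1)\geq0$, (b) becomes $(p-2)(p-3)\geq0$, and the case $s=0$ of (c) becomes $(m-1)(m-2)\geq0$. The first bound in (d) is (b) with $p=s+m$. The other two bounds hold because $\frac1{s+1}-\frac1{s+m+1}\leq\frac m{(s+1)(s+2)}$.
\end{proof}

Call a part of a local graph \textit{pendant} if it consists of a single non-isolated vertex, all of whose neighbours are mixed. Every exceptional graph has a pendant part, and we deal with pendant parts first.

\begin{lemma}\label{lemma:pendant}
Let $T$ be a local graph in which $V_b=\{z_b\}$ is pendant.
\begin{itemize}
\item If $z_b$ has degree 1, then $W(T)\geq\frac{23}6+\frac1k$, where $k$ is the index of $T$ at $b$.
\item Otherwise $W(T)\geq4$, and equality implies $R(T)>2$.
\end{itemize}
\end{lemma}
\begin{proof}
The mixed vertices outside $V_b$ are exactly the neighbours of $z_b$.

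First suppose that $z_b$ is pure, say with $t\geq1$ neighbours, all in $V_a$. By Lemma~\ref{lemma:local}(ii), each of them is adjacent only to $z_b$ and $z_c$. Let $p=|V_a|-t$, $q=|V_c|\geq1$ and $k=\deg(z_c)+1\leq p+t+1$. The other $p$ vertices of $V_a$ have degree at most $q$, and the $q-1$ vertices of $V_c\setminus\{z_c\}$ have degree at most $p$. Therefore, using Lemma~\ref{lemma:ineq}(a),
\begin{align*}
W(T)&\geq1+\frac2{p+t+1}+\frac2{q+1}+\frac1{t+1}+\frac t3+\frac p{q+1}+\frac{q-1}{p+1}+\frac1k\\
&\geq3+\frac1{t+1}+\frac t3+\frac1k+\frac2{p+t+1}-\frac1{p+1}.
\end{align*}
If $t=1$, this is at least $\frac{23}6+\frac1k$, as required. If $t\geq2$, then $p+t+1\leq(p+1)(t+1)$ gives
\[\frac1k+\frac2{p+t+1}-\frac1{p+1}\geq\frac3{p+t+1}-\frac1{p+1}\geq\frac1{p+1}\left(\frac3{t+1}-1\right)\geq\frac3{t+1}-1.\]
Hence
\[W(T)\geq2+\frac4{t+1}+\frac t3=4+\frac{(t-2)(t-3)}{3(t+1)}\geq4.\]
Equality forces $p=0$, and then $q=1$ by Lemma~\ref{lemma:ineq}(a). In that case $|V_b|=|V_c|=1$, so $R(T)>2$.

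Now suppose that $z_b$ is mixed, with neighbours $x_a$ and $x_c$. These are mixed too, so $x_a$ is adjacent to $z_c$ and $x_c$ is adjacent to $z_a$. Let $p=|V_a|-1\geq1$ and $q=|V_c|-1\geq1$. A vertex of $V_a\setminus\{x_a\}$ has all its neighbours in $V_c$, and has at most $q$ of them. Indeed, $z_a$ is not adjacent to $z_c$, and no other vertex of $V_a$ is adjacent to $x_c$. Similarly, every vertex of $V_c\setminus\{x_c\}$ has degree at most $p$. The three mixed vertices have total weight 1, so
\[W(T)\geq2+\frac2{p+2}+\frac2{q+2}+\frac p{q+1}+\frac q{p+1}>2+\frac{p+1}{q+1}+\frac{q+1}{p+1}\geq4.\qedhere\]
\end{proof}

For the remaining local graphs, we sort the pure vertices according to where their neighbours lie.

\begin{definition}
Let $T$ be a local graph.
\begin{itemize}
\item Partition the pure vertices into six \textit{classes} $V_{ij}$, for distinct $i,j\in\{a,b,c\}$, so that $V_{ij}\subset V_i$ and all neighbours of vertices in $V_{ij}$ lie in $V_j$. An isolated vertex may be put in either class of its part. Let $U_{ij}=V_{ij}\cup V_{ji}$.
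\item For a vertex $v$, let $s(v)$ and $m(v)$ be its numbers of pure and mixed neighbours, respectively.
\item Let $t_b$ be the number of mixed vertices outside $V_b$, and let
\[\Psi_b=\frac2{|V_b|+1}+w(V_b\cup V_{ab}\cup V_{cb})+\frac{t_b}6.\]
Define $\Psi_a$ and $\Psi_c$ symmetrically.
\end{itemize}
\end{definition}

Note that the pure neighbours of a vertex in $V_{ij}$ all lie in $V_{ji}$. The next lemma finds half of the required weight around any part that is not pendant.

\begin{lemma}\label{lemma:half}
If $V_b$ is not pendant, then $\Psi_b\geq2$.
\end{lemma}
\begin{proof}
Let $q=|V_b|$ and $p=|V_{ab}\cup V_{cb}|$. Every vertex of $V_{ab}\cup V_{cb}$ has degree at most $q$, and every $v\in V_b$ has $s(v)\leq p$. Each mixed vertex outside $V_b$ has exactly one neighbour in $V_b$, so $t_b=\sum_{v\in V_b}m(v)$. Thus
\[\Psi_b\geq\frac{p+2}{q+1}+\sum_{v\in V_b}\left(\frac1{p+m(v)+1}+\frac{m(v)}6\right).\]
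If $p\geq1$, this is at least $\frac{p+2}{q+1}+\frac q{p+1}\geq2$ by Lemma~\ref{lemma:ineq}(c) and (a). If $p=0$, it is at least $\frac2{q+1}+\frac{2q}3$ by Lemma~\ref{lemma:ineq}(c), which is at least 2 unless $q=1$. Finally, if $p=0$ and $q=1$, then the vertex of $V_b$ has no pure neighbour. As $V_b$ is not pendant, this vertex is isolated, and so $\Psi_b=2$.
\end{proof}

We are now ready to finish the proof.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemma~\ref{lemma:pendant}, we may assume that no part of $T$ is pendant. In particular, $T$ is not exceptional, and we need to prove (ii).

\textbf{Case 1.} There are two parts with no edge between them.

Say these parts are $V_b$ and $V_c$. Then all mixed vertices lie in $V_a$, and we may choose the classes so that $V_{bc}=V_{cb}=\emptyset$. By Lemma~\ref{lemma:half},
\[W(T)=\Psi_b+\Psi_c+\frac2{|V_a|+1}>4.\]

In the other cases, we fix any choice of the classes.

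\textbf{Case 2.} Some class has at least three vertices.

Say $V_{ac}$ is a largest class, and let $p=|V_{ac}|\geq3$ and $q=|V_{ca}|$. We have
\[W(T)-\Psi_b=\left(\frac2{|V_a|+1}+\frac2{|V_c|+1}+\frac{t_b}{12}\right)+\left(w(U_{ac})+\frac{t_b}{12}\right).\]
A part containing $t$ mixed vertices has size at most $2p+t$, and $\frac2{2p+t+1}+\frac t{12}\geq\frac2{2p+1}$ since $p\geq3$. So the first bracket is at least $\frac4{2p+1}>\frac2{p+1}$.

The mixed neighbours of vertices in $U_{ac}$ lie in $V_a\cup V_c$, and each of them has exactly one neighbour in $V_a\cup V_c$. So the second bracket is at least $\sum_{v\in U_{ac}}(w(v)+m(v)/12)$. We have $s(v)\leq p$ for $v\in V_{ca}$, and $s(v)\leq q$ for $v\in V_{ac}$. Let $g(0)=\frac12$, $g(1)=\frac5{12}$, and $g(q)=\frac1{q+1}$ for $q\geq2$. Then Lemma~\ref{lemma:ineq}(d) gives
\[W(T)-\Psi_b>p\,g(q)+\frac{q+2}{p+1}.\]
If $q\geq2$, the right-hand side is at least 2 by Lemma~\ref{lemma:ineq}(a), with $p$ and $q$ exchanged. If $q=0$ or $q=1$, it is $\frac p2+\frac2{p+1}$ or $\frac{5p}{12}+\frac3{p+1}$, respectively. Both expressions equal 2 at $p=3$ and are increasing for $p\geq3$. Hence $W(T)>4$ by Lemma~\ref{lemma:half}.

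\textbf{Case 3.} Every two parts span an edge, and every class has at most two vertices.

By Lemma~\ref{lemma:ineq}(b), $W(T)\geq3+\sum_{v\in V(T)}(w(v)-\frac16)$. A mixed vertex contributes $1/6$ to this sum, which we split equally between its two edges. Let $\ell$ be the number of edges joining two mixed vertices. For a pure vertex $v$, let $h(v)=w(v)+\frac{m(v)}{12}-\frac16$, and extend $h$ additively to sets. Then
\begin{equation}\label{eq:linear}
W(T)\geq3+\frac\ell6+h(U_{ab})+h(U_{ac})+h(U_{bc}).
\end{equation}
By Lemma~\ref{lemma:ineq}(d), $h(v)\geq\frac13-\frac{s(v)}{12}$, which is positive as $s(v)\leq2$. Writing $e(U_{ij})$ for the number of edges inside $U_{ij}$, we get
\begin{equation}\label{eq:U}
h(U_{ij})\geq\frac{|U_{ij}|}3-\frac{e(U_{ij})}6.
\end{equation}
Since $e(U_{ij})\leq|V_{ij}||V_{ji}|$ and both classes have size at most 2, it follows that $h(U_{ij})\geq\frac13$ if $|U_{ij}|=1$, and $h(U_{ij})\geq\frac12$ if $|U_{ij}|\geq2$.

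First suppose that $\ell=0$. Then every edge has a pure endpoint, so each of $U_{ab},U_{ac},U_{bc}$ contains a non-isolated vertex. We claim that they are not all singletons. Otherwise, each of the three pure vertices has a mixed neighbour. Say there is a mixed vertex in $V_a$. Its neighbours are pure, so $U_{ab}\subset V_b$ and $U_{ac}\subset V_c$, and thus $V_a$ has no pure vertex. But the vertex of $U_{bc}$ has a mixed neighbour in $V_b\cup V_c$, whose neighbour in $V_a$ is pure, a contradiction. Therefore, \eqref{eq:linear} gives $W(T)\geq3+\frac13+\frac13+\frac12>4$.

Now suppose that $\ell\geq1$, and let $x_a$ and $y_c$ be adjacent mixed vertices. By Lemma~\ref{lemma:local}(ii), $x_a$ is adjacent to $y_b$, and $y_c$ is adjacent to $x_b$. So $xya,xyb,xyc\in H$, and hence $x_i$ is adjacent to $y_j$ whenever $i\neq j$ and both belong to $T$. The copies of $x$ and $y$ in $T$ therefore induce the 6-cycle
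\[x_a\,y_c\,x_b\,y_a\,x_c\,y_b,\]
possibly with one or both of $y_a$ and $x_c$ removed.

If neither is removed, then all six vertices are mixed, so $\ell\geq6$ and $W(T)\geq4$ by \eqref{eq:linear}. Equality requires that $\ell=6$ and that there are no pure vertices, in which case $T$ is a hexagon.

Otherwise the copies of $x$ and $y$ induce a path, whose internal vertices are mixed. Each end of the path is pure, since by Lemma~\ref{lemma:local}(ii) it would otherwise be adjacent to a removed vertex. Each end also has exactly one mixed neighbour. Indeed, consider the end $x_b$ in the case that $y_a$ is removed. A mixed neighbour of $x_b$ lies in $V_c$ and is adjacent to $x_a$, and the only neighbour of $x_a$ in $V_c$ is $y_c$. The other ends are treated in the same way. Thus an end $v$ with $s(v)=0$ has $h(v)=\frac5{12}$.

If exactly one vertex is removed, we may assume by symmetry that it is $y_a$. Then $\ell\geq2$, and the ends $x_b\in V_{bc}$ and $x_c\in V_{cb}$ are not adjacent. If $|U_{bc}|=2$, then $h(U_{bc})=\frac56$. If $|U_{bc}|$ is 3 or 4, then $e(U_{bc})$ is at most 1 or 3, respectively, so $h(U_{bc})\geq\frac56$ by \eqref{eq:U}. Hence $W(T)\geq3+\frac13+\frac56>4$.

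If both vertices are removed, the ends are $y_b\in U_{ab}$ and $x_b\in U_{bc}$. Then $h(U_{ab})$ and $h(U_{bc})$ are both at least $\frac5{12}$, so $W(T)\geq3+\frac16+\frac56=4$. Equality would require that $\ell=1$ and that the two ends are the only pure vertices. Then $T$ would be the path itself, which has $R(T)>2$. This finishes Case 3 and the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:mainextremal}}\label{sec:extremal}

In this section, we use the equality cases obtained above to find the hypergraphs with exactly $\binom n2$ edges. The only outside result we need is the following theorem of Hanani.

\begin{theorem}[\cite{Han75}]\label{thm:hanani}
For $n\geq3$, a Steiner system $S(2,5,n)$ exists if and only if $n\equiv1,5\pmod{20}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mainextremal}]
First, consider the hypergraph of all triples inside the blocks of an $S(2,5,n)$. Each block contains ten triples and ten pairs, so there are $\binom n2$ edges. If $P\in K(xy)$, then the block containing $P$ contains both $x$ and $y$. Thus $K(xy)$ is the triangle on the other three vertices of the block containing $xy$, and the hypergraph is $\cC_4^3$-free by Lemma~\ref{lemma:intersecting}.

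Conversely, let $H$ be $\cC_4^3$-free with $n$ vertices and $\binom n2$ edges. By Theorem~\ref{thm:mainbound}, $|\partial H|=|D(H)|=|H|$, so equality holds in Proposition~\ref{prop:average}. By Theorem~\ref{thm:local}(ii), for every edge $e$, either $R(T_e)>2$ or $T_e$ is a hexagon, in which case $R(T_e)=2$. On the other hand, $\sum_{e\in H}R(T_e)=2|\partial H|=2|H|$ by Proposition~\ref{prop:count}. Hence every $T_e$ is a hexagon.

If $T_{abc}$ is a hexagon formed by copies of $x$ and $y$, then all ten triples in $\{a,b,c,x,y\}$ are edges, and $N(ab)=\{c,x,y\}$. Since every pair $P$ lies in $\partial H$, it follows that $B(P)=P\cup N(P)$ is always a 5-element set all of whose triples are edges. For any pair $P'\subset B(P)$ we then have $B(P)\subset B(P')$, and so $B(P')=B(P)$. Therefore, the distinct sets $B(P)$ are the blocks of an $S(2,5,n)$, and the edges of $H$ are exactly the triples inside these blocks. The last statement now follows from Theorem~\ref{thm:hanani}.
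\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We end with two questions. For $n\geq3$ with $n\not\equiv1,5\pmod{20}$, Theorems~\ref{thm:furedi}, \ref{thm:mainbound} and~\ref{thm:mainextremal} give
\[\binom n2-\ceil{\frac{2(n-1)}3}\leq\ex(n,\cC_4^3)\leq\binom n2-1.\]
Here the construction from Theorem~\ref{thm:furedi} competes with packings of 5-element blocks, so we expect the answer to depend on divisibility conditions.

\begin{question}
What is $\ex(n,\cC_4^3)$ for large $n$ with $n\not\equiv1,5\pmod{20}$?
\end{question}

The two constructions are very different, but both have $(1+o(1))\binom n2$ edges. Moreover, the inequality $2|H|\leq|\partial H|+|D(H)|$ has equality cases that resemble neither of them. For instance, take the $3t$ triples formed by a side of a fixed triangle and one of $t$ further vertices. For $t\geq2$, this $\cC_4^3$-free hypergraph has $|\partial H|=3t+3$ and $|D(H)|=\binom t2+3$, so equality holds for $t=3$ and $t=4$. It would be interesting to know whether such pieces can make up a positive proportion of a nearly extremal hypergraph.

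\begin{question}
What is the structure of the $\cC_4^3$-free hypergraphs with $n$ vertices and $(1-o(1))\binom n2$ edges?
\end{question}

\end{document}
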